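\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spn}{span}

\newtheorem{thm}{Theorem}
\newtheorem{pquestion}{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[CR Lichnerowicz conjecture in dimension five]{The Lichnerowicz conjecture for five-dimensional CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
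We prove that a smooth closed nondegenerate CR manifold of dimension five which admits an essential CR vector field is locally CR flat. More precisely, if such a manifold is not flat, then the identity component of its automorphism group preserves a contact form. This settles the lowest-dimensional case of the problem left open by the counterexamples of Case, Curry and Matveev. Neither real-analyticity nor any topological hypothesis is needed.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A group of conformal transformations is \emph{essential} if it preserves no metric in the conformal class. Obata~\cite{Obata} and Ferrand~\cite{Ferrand} confirmed the conjecture of Lichnerowicz that the round sphere is the only closed Riemannian manifold with such a group. Likewise, a CR vector field on a pseudohermitian manifold $(M^{2n+1},J,\theta)$ is \emph{essential} if its flow preserves none of the contact forms $e^\Upsilon\theta$. By a theorem of Schoen~\cite{Schoen}, a closed connected strictly pseudoconvex manifold other than the standard sphere has compact automorphism group, and so has no essential vector fields.

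In mixed signature one can only hope for a local conclusion. Following a question of D'Ambra and Gromov~\cite{DG} in conformal geometry, Case, Curry and Matveev~\cite{CCM} asked the following.

\begin{pquestion}
\label{q:main}
Must a closed connected nondegenerate pseudohermitian manifold with an essential CR vector field be locally CR flat?
\end{pquestion}

Adapting conformal examples of Frances~\cite{Frances15}, they showed that the answer is no in signature $(p,q)$ with $p,q\geq2$. Erickson~\cite{Erickson} and Aldape~\cite{Aldape} extended this to other parabolic geometries of real rank at least three. The remaining signature $(1,n-1)$ has real rank two, and there only noncompact counterexamples were found in~\cite{CCM}. This case is the CR counterpart of the Lorentzian Lichnerowicz conjecture. The latter was proved for real-analytic manifolds of dimension three by Frances and Melnick~\cite{FM}, and for simply connected real-analytic manifolds by Melnick and Pecastaing~\cite{MP}; see also~\cite{DFMPZ}.

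We answer Question~\ref{q:main} affirmatively in dimension five, in the smooth category.

\begin{thm}
\label{thm:main}
Let $(M^5,J,\theta)$ be a smooth closed connected nondegenerate pseudohermitian manifold which is not locally CR flat. Then the identity component $\Aut_0(M)$ of its CR automorphism group preserves a smooth contact form. In particular, $M$ has no essential CR vector field.
\end{thm}

Thus the answer to Question~\ref{q:main} is yes in dimensions three and five, and no in dimensions nine and higher. We do not treat signature $(1,n-1)$ with $n\geq3$, nor the other components of the automorphism group.

Unlike in the definite case, $\Aut_0(M)$ need not be compact. Let $F$ be a smooth real function on $\bC^2\setminus\{0\}$ with $F(c\pi)=|c|^2F(\pi)$, and consider
\[ \{[\omega:\pi]\in\bC\bP^3 : \pi\neq0,\ \Real(\omega_0\bar\pi_0+\omega_1\bar\pi_1)=F(\pi)\}. \]
This hypersurface has signature $(1,1)$ and is not flat for generic $F$. It is invariant under $\omega\mapsto\omega+iA\pi$ for every Hermitian matrix $A$. Its quotient by a lattice of trace-free matrices is $T^3\times S^2$, on which each $A$ with nonzero trace generates a flow that is not relatively compact. If $A$ is indefinite, then the generator $X$ is tangent to the contact distribution along a hypersurface, so the obvious invariant form $\theta/\theta(X)$ is singular. We deduce Theorem~\ref{thm:main} by showing that the fibration of this example has an analogue in general. Here $S$ denotes the Chern tensor.

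\begin{thm}
\label{thm:structure}
Let $M$ be as in Theorem~\ref{thm:main}, of signature $(1,1)$, and suppose that $\Aut_0(M)$ is noncompact. Then either the scalar invariant $|S|^2$ vanishes nowhere, or $M$ has a Riemannian foliation of codimension two, defined by a parallel isotropic plane of tractors, which is tangent to every CR vector field whose flow is not relatively compact.
\end{thm}

The proof has two parts. We first show that, if $|S|^2\equiv0$, the nonflat set carries such a foliation, with bounded holonomy along its leaves. Since a smooth structure may be flat on an open set, we must then continue the foliation across the flat part of $M$. Our use of stable sequences follows Frances~\cite{Frances07,Frances12}, and the estimate for the most contracted direction in Lemma~\ref{lem:bounded} is modeled on Zeghib~\cite{Zeghib}. The passage from bounded holonomy to a transverse metric is in the spirit of Tarquini~\cite{Tarquini}.

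In Section~\ref{sec:tractors} we set up the tractor calculus. In Section~\ref{sec:local} we find the foliation on a dense subset of the nonflat set, and in Section~\ref{sec:leaves} we study its leaves. In Section~\ref{sec:translation} we show that the vector field acts on the leaves by translations. In Section~\ref{sec:proof} we extend the foliation to $M$ and prove both theorems.

\section{Tractors and stable points}
\label{sec:tractors}

By Schoen's theorem we may assume that $M$ has signature $(1,1)$. Until the end of Section~\ref{sec:proof}, $M$ is as in Theorem~\ref{thm:main}, $H=\ker\theta$, and $X$ is a CR vector field whose flow $\phi_t$ is \emph{not relatively compact} in $\Aut(M)$.

We use the tractor calculus of Gover and Graham~\cite[\S3]{GG}. It provides a complex vector bundle $\mT$ of rank four, a Hermitian form $\lp\cdot,\cdot\rp$ of signature $(2,2)$, a null line bundle $L\subset\mT$, and a unitary connection $\nabla$. These exist locally and are unique up to fourth roots of unity, an ambiguity which affects none of the subspaces, norms or endomorphisms below. We write $\xi$ for a nonvanishing local section of $L$.

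The map $Y\mapsto\nabla_Y\xi\bmod L$ identifies $TM$ with the tangent space at $L$ of the quadric of null lines, and $H$ with $\Hom(L,L^\perp/L)$. The curvature $\kappa$ annihilates $L$, so the Bianchi identity gives
\begin{equation}
\label{eqn:bianchi}
\kappa\wedge\nabla\xi=0 .
\end{equation}
The restriction of $\kappa$ to $H\times H$ acts on $L^\perp/L$ by $S$, and $\kappa$ vanishes on every open set on which $S$ does. The tensor $S$ is determined by the real quartic $S(Y,\bar Y,Y,\bar Y)$ on the circle of null lines in $H$, and we speak of the \emph{roots} of $S$.

The field $X$ determines a nowhere vanishing, trace-free, skew-Hermitian endomorphism $s$ of $\mT$ such that
\[ \nabla_X\xi\equiv s\xi \bmod L, \qquad \nabla s=\pm\kappa(\cdot,X); \]
see~\cite{Cap}. The flow lifts to maps $A_t(x)\colon\mT_x\to\mT_{\phi_t(x)}$ preserving $\lp\cdot,\cdot\rp$, $L$, $\nabla$ and $s$. In a frame which is parallel along an orbit, $A_t=e^{ts}$. The function $\sigma:=\theta(X)$ is a nonzero multiple of $i\lp s\xi,\xi\rp$. Set
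\[ W:=\{S\neq0\},\qquad U:=\{\sigma\neq0\}. \]
The set $U$ is dense, since a contact vector field tangent to $H$ on an open set vanishes there.

A \emph{null basis} of $\mT_x$ is a basis $v_1,\dotsc,v_4$ with $\lp v_1,v_4\rp=\lp v_2,v_3\rp=1$ and all other pairings zero. Fix a Riemannian metric on $M$ and a positive definite metric on $\mT$ for which each fiber has an orthonormal null basis. In suitable orthonormal null bases,
\[ A_t(x)=\operatorname{diag}(a,b,b^{-1},a^{-1}),\qquad a\geq b\geq1 . \]
Let $\mu=\mu_t(x)$ be the norm of $A_t(x)$ on $L$. Then $\sigma(\phi_tx)\asymp\mu^{-2}\sigma(x)$ and the Jacobian of $\phi_t$ is $\asymp\mu^{-6}$. Implied constants never depend on the time, on the index of a sequence, or on the path under consideration. The group $\Aut(M)$ acts freely and properly on the Cartan bundle (cf.\ \cite[Ch.~I, \S3]{Kobayashi}), and $\{\phi_t\}$ is a closed subgroup. Hence
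\begin{equation}
\label{eqn:proper}
a_t(x)\to\infty \quad\text{uniformly in $x$ as $|t|\to\infty$.}
\end{equation}

The \emph{development} of a path $\gamma$ from $x$ is the curve of null lines in $\mT_x$ obtained by parallel translation of $L$. That of $\phi_t\circ\gamma$ is its image under $A_t(x)$. By compactness, translation along a path of length $l$ distorts norms by at most $e^{Cl}$. Moreover, every sufficiently short curve of null lines starting at $L$ is the development of a unique path, whose length is comparable.

Given a sequence $t_k$, we abbreviate $A_{t_k}$, $a_{t_k}$, and so on, by $A_k$, $a_k$. A point $x$ is \emph{stable} for $(t_k)$ if $\mu_k(x)\gtrsim a_k(x)\to\infty$. This property is invariant under the flow.

\begin{lem}
\label{lem:open}
Suppose that $x_k\to x$ and $\mu_k(x_k)\gtrsim a_k(x_k)\to\infty$. Then all points near $x$ are stable, and the maps $\phi_{t_k}$ are equicontinuous near $x$.
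\end{lem}

\begin{proof}
We have $|d\phi_t|\lesssim a/\mu$. Suppose that $a/\mu\leq C$ at $x_k$, and consider a path of length $l$ from $x_k$ along which $a/\mu\leq2C$. Its image has length $O(Cl)$, so $A_k$ changes along it by factors $1+O(Cl)$ on either side. If $l\ll C^{-2}$, then $a$ and $\mu$ change by at most ten percent. Hence the bound $a/\mu\leq2C$ persists.
\end{proof}

\begin{lem}
\label{lem:normal}
Let $V\subset U$ be open, let $x_k\to x\in V$, and suppose that $\mu_k(x_k)\to\infty$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item $V$ contains a point which is stable for $(t_k)$.
\item $b_k\to\infty$, $a_k/b_k\to\infty$, and $A_k(x_k)=\operatorname{diag}(a_k,b_k,b_k^{-1},a_k^{-1})$ in bounded null bases whose second vectors span $L$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the orthonormal null bases $v_i$ at $x_k$ converge, and that each of $b_k$ and $a_k/b_k$ is bounded or divergent. Write a unit vector of $L$ as $\xi=\sum\xi_iv_i$. Since $A_ksA_k^{-1}$ is bounded, $s(x)$ preserves the limit of $\spn(v_3,v_4)$ if $b_k\to\infty$, and that of $\spn(v_4)$ if $a_k/b_k\to\infty$. Since $\sigma(x)\neq0$, no $s$-invariant isotropic subspace contains $L$. So if $a_k\asymp b_k$ or $\xi_1\not\to0$, then $\mu_k\asymp a_k$ and Lemma~\ref{lem:open} applies. Assume therefore that $a_k/b_k\to\infty$ and $\xi_1\to0$. Then $(\xi_2,\xi_3)\not\to0$, and $\xi_2\not\to0$ if $b_k\to\infty$.

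Suppose that $a_k|\xi_1|/b_k\to\infty$. Choose $w=\xi_1v_1+cv_j$, with $j\in\{2,3\}$ and $|c|\lesssim|\xi_1|$, such that $\Real\lp w,\xi\rp=0$. For fixed small $\eta$, the curve $\xi+rw$, $0\leq r\leq\eta/|\xi_1|$, consists of null vectors and has length $O(\eta)$. Its image under $A_k$ has length tending to zero. It therefore develops a path in $V$ at whose endpoint $\mu_k\asymp a_k$, and (1) holds.

Otherwise $|\xi_1|\lesssim b_k/a_k$, so $\mu_k\asymp b_k\to\infty$. Write $\xi/\xi_2=n_kv_2$, with $n_k$ in the Heisenberg group generated by the root spaces $v_2\mapsto v_1$, $v_2\mapsto v_4$ and $v_2\mapsto v_3$. Conjugation by $A_k$ multiplies these by $a_k/b_k$, $(a_kb_k)^{-1}$ and $b_k^{-2}$. Thus $n_k$ and $A_kn_kA_k^{-1}$ are bounded, and applying them to the two bases gives (2).
\end{proof}

\section{The local structure of the nonflat set}
\label{sec:local}

We call an open set a \emph{plane wave} if it carries a parallel bundle $\Pi\subset\mT$ of isotropic planes such that $s\Pi\subset\Pi$, $L\not\subset\Pi$ at every point, and $\kappa(Y,\cdot)\Pi=0$ for all $Y\in\mF$. Here
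\[ \Lambda:=\Pi\cap L^\perp,\qquad \mF:=\{Y : \nabla_Y\xi\perp\Lambda\}, \]
so that $\Lambda$ is a line, $\Lambda^\perp=L+\Pi$, and $\kappa\Pi\subset\Lambda$. The rank three distribution $\mF$ is the kernel of the second fundamental form of $\Lambda$ in $\Pi$. It follows that $\mF$ is integrable, that $(\Pi,\nabla,\Lambda)$ is pulled back from the local leaf spaces, and that $TM/\mF\cong\Hom(\Lambda,\Pi/\Lambda)$. A path is \emph{leafwise} if it lies in a leaf; equivalently, if its development lies in $\Lambda^\perp$. The field $X$ is tangent to $\mF$ exactly where $\Lambda$ is an eigenline of $s$.

\begin{lem}
\label{lem:stable}
Let $x$ be stable. Pass to a subsequence so that, near $x$, $\phi_{t_k}\to\Phi$ in $C^1$ and $A_k/a_k\to B$. If $x\in W$, then $b_k\to\infty$. If $b_k\to\infty$, then the planes $\spn(v_3,v_4)$ converge to a plane $\Pi\subset\ker B$ which makes a neighborhood of $x$ a plane wave. Moreover:
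\begin{enumerate}
\item either $\ker B=\Pi$ and $\ker d\Phi=\mF$, or $\kappa\Pi=0$ and $\ker B=e^\perp$ for an eigenline $e\subset\Pi$ of $s$;
\item for any leafwise path $c$ from $x$, in any plane wave extending this one, the length of $\phi_{t_k}\circ c$ tends to zero.
\end{enumerate}
\end{lem}

\begin{proof}
By equicontinuity, the limits of $\spn(v_3,v_4)$ (if $b_k\to\infty$) and $e:=\lim\spn(v_4)$ (if $a_k/b_k\to\infty$) are parallel. They are $s$-invariant as in Lemma~\ref{lem:normal}, and $B\xi\neq0$ by stability. We have $d\Phi(Y)=0$ exactly when $B\nabla_Y\xi\in BL$, and in that case $A_k\kappa(Y,Z)A_k^{-1}\to0$ for every $Z$.

If $a_k\asymp b_k$, then $\ker B=\Pi$ and $\ker d\Phi=\mF$, and $\kappa(Y,Z)\Pi=0$ for $Y\in\mF$. If $a_k/b_k\to\infty$, then $\ker B=e^\perp$ and $d\Phi=0$. When $b_k$ is bounded, $\kappa$ then takes values in the nilradical of the stabilizer of $e$. As it annihilates $\xi\notin e^\perp$, it vanishes, and $x\notin W$. When $b_k\to\infty$, we get $\kappa\Pi\subset e\cap\Lambda=0$.

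For (2), the development of $c$ is $\xi+p(u)$ with $p(u)\in\Pi\subset\ker B$. So the length of its image under $A_k$ tends to zero.
\end{proof}

On $U$ we work with the invariant contact form $\theta/|\sigma|$. It is torsion-free, with Reeb field $\pm X$; the sign is immaterial and we take it to be $+$. Let $h$ be its Levi form, and let $P$ be its Schouten tensor~\cite{GG}, viewed as a Hermitian endomorphism of $H$. Tractors split as $(\alpha,v,\beta)$ with $v\in H$ and $\xi=(0,0,1)$, and $\lp\cdot,\cdot\rp=\alpha\bar\beta'+\beta\bar\alpha'+h(v,v')$. The formulas of~\cite[\S3]{GG}, after conjugation, give
\begin{equation}
\label{eqn:general}
\nabla_Z(0,v,0)=(*,\nabla_Zv,*),\qquad s\xi=(i,0,*)
\end{equation}
for $Z\in H$. If $\tr P\equiv0$, they become
\begin{equation}
\label{eqn:sasaki}
\begin{split}
\nabla_Z(\alpha,v,\beta)&=\bigl(\nabla_Z\alpha-h(v,Z),\ \nabla_Zv+\beta Z+\alpha PZ,\ \nabla_Z\beta-h(v,PZ)\bigr),\\
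s(\alpha,v,\beta)&=i\bigl(\beta,\ Pv,\ \tfrac12\tr(P^2)\,\alpha\bigr).
\end{split}
\end{equation}

\begin{lem}
\label{lem:sasaki}
Suppose that, on an open subset of $W\cap U$, $S$ has a root $\ell=\spn(v)$ of multiplicity at least three which is Tanaka--Webster parallel. Then $Pv=\rho v$ with $\rho$ imaginary, and $s^2=|\rho|^2$. The tractors $y=(0,v,0)$ and $f=(1,0,\rho)$ span an isotropic plane $\Pi$ on which $s=i\rho$, and
\[ \nabla y\in\Pi,\qquad \nabla f\equiv d\rho\otimes\xi \bmod\Pi . \]
If $\rho$ is constant, then $\Pi$ defines a plane wave. If in addition $\nabla P=0$ and $\ell$ is a quadruple root, then $\kappa\Pi=0$.
\end{lem}

\begin{proof}
Since $\ell$ is parallel, $R(Z,\bar Z',v,\bar v)=0$. The Chern part of this expression vanishes because $\ell$ is a triple root. Hence
\[ h(Pv,v)h(Z,Z')+h(PZ,v)h(v,Z')+h(Pv,Z')h(Z,v)=0 . \]
Taking $Z=v$ gives $Pv=\rho v$, and then the identity gives $\Real\rho=0$. So $\tr P=0$ and $P^2=\rho^2$, and $P+\rho$ has image in $\ell$. The stated formulas now follow from~\eqref{eqn:sasaki}.

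Let $\rho$ be constant. Then $\nabla P$ annihilates $\ell$. By the Bianchi identity $\nabla_\gamma P_{\alpha\bar\beta}=\nabla_\alpha P_{\gamma\bar\beta}$, it vanishes whenever any of its three arguments lies in $\ell$. In the formulas for $\kappa$ in~\cite[\S3]{GG}, only $S$ and $\nabla P$ survive. Since $\mF=\ell\oplus\bR X$, the last two assertions follow.
\end{proof}

\begin{lem}
\label{lem:recurrence}
Let $O$ be an invariant open set with compact closure in $U$. At a dense set of points $x\in O$, any given finite collection of invariant tensors on $H$ is fixed by a nontrivial unipotent or $\bR$-split one-parameter subgroup of $SU(H_x)$. Consequently, $|S|^2$ vanishes either nowhere or identically on $M$.
\end{lem}

\begin{proof}
The flow preserves a finite volume on $O$, so recurrent points are dense. Along the return times of such a point, $d\phi_t|_H$ diverges in $U(1,1)$ by~\eqref{eqn:proper}, while the images of the tensors converge to their initial values. Orbits of real algebraic representations are locally closed. So the stabilizer is a noncompact algebraic group, and it contains a subgroup of the stated kind.

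A nonzero quartic fixed by a unipotent subgroup has a quadruple root, and $|S|^2=0$. One fixed by a split subgroup has two double roots, and $|S|^2\neq0$. The function $I:=\sigma^2|S|^2$ is smooth and invariant on $M$, and each set $\{|I|>c\}$, $c>0$, has compact closure in $U$. Apply the first assertion there to $(S,dI|_H)$. The subgroup must be split, so it fixes no nonzero covector, and $dI=0$. Thus $I$ is locally constant where it is nonzero, and hence is constant.
\end{proof}

\emph{From now on we assume that $|S|^2\equiv0$.}

\begin{lem}
\label{lem:bounded}
Let $V$ be open with compact closure in $W\cap U$. If $\mu$ is bounded on $V\times\bR$, then $V$ is a plane wave with $\kappa\Pi=0$ and $s\Pi=0$.
\end{lem}

\begin{proof}
The set $O=\bigcup_t\phi_t(V)$ has compact closure in $U$. By Lemma~\ref{lem:recurrence}, $(S,P,\nabla S)$ is fixed by a unipotent subgroup at a dense set of points. In particular $S$ has a quadruple root $\ell$ on $V$.

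Choose a positive definite metric $g$ on $H$ compatible with $h$, viewed as a section of the bundle of hyperbolic planes associated to $(H,h)$. Let $r_t=\|d\phi_t|_H\|$, which tends to infinity uniformly on $O$. The section $\phi_t^*g$ lies at distance $2\log r_t$ from $g$, and its covariant derivative is $O(r_t)$. The endpoint of the ray from $g$ through $\phi_t^*g$ is the most contracted null line $\ell_t$. Its covariant derivative is therefore $O(r_t\cdot r_t^{-2})$, and any limit of $\ell_t$ is parallel. Such a limit is a root of $S$, because $S$ is bounded on $O$. So $\ell$ is parallel, and Lemma~\ref{lem:sasaki} applies.

Since $P$ commutes with a unipotent subgroup, $\rho=0$. Also $\nabla S=\omega\otimes S$ for a real one-form $\omega$, and unipotent invariance gives $\omega(\ell)=0$. Thus $S$ is divergence-free. Its divergence is a nonzero multiple of $\nabla P$ by the Bianchi identities~\cite[Lemma~2.2]{Lee}. Hence $\nabla P=0$.
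\end{proof}

\begin{lem}
\label{lem:unbounded}
Let $V\subset W\cap U$ be open, and let $J$ be $\bR$ or $(-\infty,0]$. Suppose that $\mu$ is unbounded on $V'\times J$ for every nonempty open $V'\subset V$, and that no point of $V$ is stable for a sequence in $J$. Then the hypothesis of Lemma~\ref{lem:sasaki} holds on a nonempty open subset of $V$.
\end{lem}

\begin{proof}
Alternative (2) of Lemma~\ref{lem:normal} holds at a dense set of points $x\in V$. We may assume that the bases converge. They determine a basis $Y_1,Y_4$ of $H$, where $Y_i\colon v_2\mapsto v_i$. The map $d\phi_{t_k}$ multiplies $Y_1$ by $a_k/b_k$ and $Y_4$ by $(a_kb_k)^{-1}$, and it multiplies $TM/H$ by $b_k^{-2}$. So a component of $S(x_k)$ with $j$ arguments $Y_1$ and $4-j$ arguments $Y_4$ is $O(a_k^{2j-4}b_k^{-2})$. Hence $Y_4$ spans a root $\ell$ of multiplicity at least three at $x$. Shrinking $V$, we may assume that this root is a smooth line field.

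Let $Z$ be a matrix of degree $-1$ in the grading defined by the basis. Consider the path with development $e^{rZ}v_2$, together with the frame $v_i(r)$ obtained by parallel translation of $e^{rZ}v_i$. Let $g(r)$ be the component $S(Y_4,\bar Y_4,Y_4,\bar Y_4)$ in this frame. Since $A_kZA_k^{-1}=O(a_k/b_k)$, at $x_k$ we have
\[ g^{(j)}(0)=O\bigl(a_k^{-4}b_k^{-2}(a_k/b_k)^j\bigr). \]
So $g(r)=O(r^5)$ at $x$. As $S\neq0$, the line spanned by $Y_4(r)$ differs from $\ell$ by $O(r^{5/4})$.

By~\eqref{eqn:general}, $y=(0,v,0)$ spans the line orthogonal to $s\xi$ in the plane corresponding to $\ell$. At $x$ the vector $v_4$ is an eigenvector of $s$ orthogonal to $\xi$, so it spans this line. Thus, up to scale, $y=v_4(r)+c(r)v_2(r)+o(r)$ with $c(0)=0$. Since $Zv_4\in\spn(v_3)$, we get $\lp\nabla y,y\rp=0$ in the direction of the path. By~\eqref{eqn:general} this says that $\nabla v\in\ell$. These directions exhaust $H_x$, the points $x$ are dense, and $\ell$ is invariant under $X$. Hence $\ell$ is parallel.
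\end{proof}

\begin{prop}
\label{prop:types}
Every nonempty open subset of $W$ contains a nonempty plane wave $V\subset U$ of one of the following types.
\begin{enumerate}
\item[(a)] $V$ consists of stable points, and $\Pi$ is as in Lemma~\ref{lem:stable}.
\item[(b)] $\kappa\Pi=0$ and $s\Pi=0$.
\item[(c)] $s|_\Pi$ is scalar, $\mu$ is unbounded on $V'\times\bR$ for every nonempty open $V'\subset V$, and $\|A_t|_\Pi\|\gtrsim1$ on $V$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:stable}, \ref{lem:bounded} and~\ref{lem:unbounded}, we may assume that $V$ has compact closure in $W\cap U$, that it contains no stable point, that $\mu$ is unbounded as in (c), and that Lemma~\ref{lem:sasaki} applies. If $\rho\equiv0$, then $s$ factors through $\mT/\Pi\to\Pi$. So $1\lesssim|s(\phi_tx)|\lesssim\|A_t|_\Pi\|^2$, and we have (c).

Otherwise, shrink $V$ so that $\rho$ is bounded away from zero, and let $O=\bigcup_t\phi_t(V)$. On $\bar O$ the bundle $\mT$ splits into the two eigenbundles of $s$, and over $O$ one of them is $\Pi$. Write $\xi=\xi'+\xi''$ with $\xi'\in\Pi$. A point of $\bar O$ at which $L$ lies in an eigenspace is a fixed point, and it is stable for $t\to+\infty$ or $t\to-\infty$. By Lemma~\ref{lem:open}, $V$ would then contain a stable point. Hence $|\xi'|\asymp|\xi''|\asymp|\xi|$ on $O$. In particular $\|A_t|_\Pi\|\gtrsim\mu_t\gtrsim1$.

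It remains to see that $\rho$ is constant. If not, apply Sard's theorem to the invariant function $\tr s^2$ on $M$, and shrink $V$ so that $|d\rho|\asymp1$ on $O$. The second fundamental form of the eigenbundle $\Pi$ is bounded. It annihilates $y$ and sends $f$ to $d\rho\otimes\xi''$. Since $\lp f,\xi''\rp=1$ and $\lp y,\xi''\rp=0$, the norm of $f$ modulo $y$ is $\asymp|\xi''|^{-1}$. Therefore $|\xi|^2\lesssim1$ on $O$. As $\xi$ is normalized by the invariant contact form, $\mu$ is bounded on $V\times\bR$, a contradiction.
\end{proof}

\section{The leaves of a plane wave}
\label{sec:leaves}

For $v\in\mT$ set $B_v:=i\lp\cdot,v\rp v$. The real span $\ft(\Pi)$ of the $B_v$, $v\in\Pi$, is the space of skew-Hermitian endomorphisms annihilating $\Pi$. Those which also annihilate $\xi$ are the multiples of $B_y$, where $y$ spans $\Lambda$.

Let $d$ be the distance from $L$ to $\Pi$. Choose $y\in\Lambda$ and $f\in\Pi/\Lambda$ parallel along the leaves. Write $\nabla y\equiv\vartheta\otimes f \bmod\Lambda$ and $\omega:=i\vartheta\wedge\bar\vartheta$. Up to sign, $\vartheta=\lp y,\nabla\xi\rp/\lp f,\xi\rp$. For unit vectors, the denominator has size $d$, and the wedge product of the numerator with its conjugate has norm $\gtrsim d$. So $|\omega|\asymp1$ if $d\gtrsim1$, and $|\omega|\to\infty$ as $d\to0$. The curvature $\kappa|_\Pi$ is $\omega$ times a leafwise parallel endomorphism. If $\kappa\Pi=0$, then~\eqref{eqn:bianchi} and $d^\nabla\kappa=0$ give
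\begin{equation}
\label{eqn:typeN}
\kappa=F\,\omega\otimes B_y,\qquad F \text{ constant along the leaves.}
\end{equation}

Let $G$ be the set of points at which $\kappa\neq0$ and which lie in a plane wave. By Proposition~\ref{prop:types}, $G$ is dense in $\{\kappa\neq0\}$.

\begin{lem}
\label{lem:continue}
The plane $\Pi$ is unique on $G$. Let $p_j\in G$ converge to $p$, with $\Pi(p_j)\to\Pi_0$ and $L\not\subset\Pi_0$. Suppose that $\kappa(p)\Pi_0\neq0$, or that $\kappa(p)\neq0$ and $\kappa\Pi=0$ throughout $G$. Then $p\in G$ and $\Pi(p)=\Pi_0$.
\end{lem}

\begin{proof}
Let $q\in G$ with $(q,\Pi(q))$ close to $(p,\Pi_0)$. There are vector fields $Y,Z$ near $q$ with $\kappa(Y,Z)=\varphi B_y$ and $|\varphi(q)|\gtrsim1$, all with uniformly bounded derivatives. In the second case this is~\eqref{eqn:typeN}. In the first case take $Y\in\mF$. Indeed, the vectors $\nabla_Y\xi$, $Y\in\mF$, span $L+\Pi$ modulo $L$, so by~\eqref{eqn:bianchi} the size of $\kappa(\mF,\cdot)$ controls that of $\kappa|_\Pi$.

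Differentiating twice across the leaves shows that each unit element of $\ft(\Pi(q))$ is a bounded combination of values of $\kappa$, $\nabla\kappa$ and $\nabla^2\kappa$ at $q$. Suppose that these values preserve an isotropic plane $\Pi'$ up to an error $\eta$. Then $|\lp v',v\rp|^2=|\lp B_vv',v'\rp|\lesssim\eta$ for unit vectors $v\in\Pi(q)$ and $v'\in\Pi'$. So $\Pi'$ is within $O(\sqrt\eta)$ of $\Pi(q)$. Taking $\eta=0$ proves uniqueness on a dense subset of $G$, and hence on $G$.

If $q'\in G$, then all derivatives of $\kappa$ at $q'$ preserve $\Pi(q')$. By Taylor's theorem, the translate of $\Pi(q')$ along the geodesic to $q$ satisfies the above with $\eta=O(\operatorname{dist}(q,q')^4)$. It is therefore within $O(\operatorname{dist}(q,q')^2)$ of $\Pi(q)$. Taking $q=p_j$ shows that $\Pi(q')$ is close to $\Pi_0$ for all $q'\in G$ near $p$, so the estimate holds for all pairs of such points. As $G$ is dense near $p$, $\Pi$ extends to a parallel plane there. The remaining conditions hold by continuity.
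\end{proof}

We say that a plane wave is \emph{complete} if its leaves are complete for the induced Riemannian metric. Set $G_1:=\{x\in G:\kappa\Pi\neq0\}$.

\begin{lem}
\label{lem:complete}
The plane wave $G_1$ is complete. If $G_1$ is empty, then $G$ is complete. There is a constant $d_0>0$ such that $d\geq d_0$ on every complete plane wave.
\end{lem}

\begin{proof}
Along a leafwise path of finite length, $\kappa|_\Pi$ (respectively $\kappa$) is $\omega$ times a nonzero parallel endomorphism. Since $\kappa$ is bounded, $d$ stays away from zero, and Lemma~\ref{lem:continue} applies at the endpoint.

For the last assertion, write $\xi=\xi'+\xi''$, with $\xi'\in\Pi$ and $\xi''$ orthogonal to $\Pi$ for the positive definite metric. The vectors $\xi'+r\xi''$, $0\leq r\leq1$, are null and lie in $\Lambda^\perp$. If $d$ is small, they develop a leafwise path of finite length at whose end $L\subset\Pi$. This contradicts completeness.
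\end{proof}

For a leafwise path $c$ in a complete plane wave, let $\tau(c)$ denote parallel translation of $\Pi$. Let $\nu(c)$ and $\nu'(c)$ be its norms on $\Lambda$ and on $\Pi/\Lambda$, and set $\lambda(c):=\nu'(c)/\nu(c)$. Then $\lambda(c)$ is comparable to the derivative of the holonomy of $\mF$ along $c$, and $|\omega|$ changes by a factor $\asymp\lambda(c)^{-2}$. Since $L$ is dual to $\Pi/\Lambda$, the norm of $A_t$ on $\Pi/\Lambda$ is $\asymp\mu_t^{-1}$.

\begin{lem}
\label{lem:slide}
There are $\delta,\varepsilon>0$ with the following property. Let $\mW$ be a complete plane wave, and let $\Sigma\subset\mW$ be a small disc through $x$, uniformly transverse to $\mF$. Let $\Delta\ni\Lambda_x$ be a round disc in $\bP(\Pi_x)$ such that each path from $\Lambda_x$ made of two circular arcs in $\Delta$ is the development of $\Lambda$ along a path in $\Sigma$. Let $c$ be a leafwise path from $x$ with $\diam\tau(c')\Delta\leq\delta$ for every initial segment $c'$ of $c$.

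Then each of these paths in $\Sigma$ slides along $c$. If it ends at $q$, this gives a leafwise path $c_q$ from $q$ such that $\tau(c_q)$ equals $\tau(c)$ up to translations along paths of length $O(\delta)$. If $\diam\tau(c)\Delta=\delta$, then $\mW$ contains a ball of radius $\varepsilon$, each point of which is the end of a leafwise path $\tilde c$ from $\Sigma$ with $\lambda(\tilde c)\gtrsim1/\diam\Delta$.
\end{lem}

\begin{proof}
Since $(\Pi,\nabla,\Lambda)$ is pulled back from the local leaf spaces, sliding a transverse path along $c'$ transforms the development of $\Lambda$ by $\tau(c')$. The new development has length $O(\delta)$, and so does the new path, because $d\geq d_0$. It therefore stays in the region around $c$ where the leaves are uniformly transverse to the normal discs of $c$. By completeness the sliding continues to the end of $c$.

Suppose that $\diam\tau(c)\Delta=\delta$. Consider the paths which run to the center of $\tau(c)\Delta$ and then radially inside the concentric disc of half the size. They arise by sliding, and their endpoints fill a transverse disc of definite size. The leaves through this disc cover a ball of definite radius. The bound on $\lambda$ is the Schwarz lemma for $\tau(c)^{-1}$.
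\end{proof}

\begin{lem}
\label{lem:fat}
Let $\Theta$ be a positive continuous function on a complete plane wave $\mW$, and let $V\subset\mW$ be open. Suppose that, for leafwise paths $c$ starting in $V$, the value of $\Theta$ at the end of $c$ tends to zero uniformly as $\lambda(c)\to\infty$. Then $\|\tau(c)\|\lesssim\nu(c)$ for leafwise paths starting in a given compact subset of $V$.
\end{lem}

\begin{proof}
We claim that there is $r>0$ such that, if $\Delta$ is the disc of radius $r$ about $\Lambda$, then $\diam\tau(c)\Delta<\delta$ for all such paths. Otherwise let $r\to0$, and stop each offending path when the diameter first equals $\delta$. Lemma~\ref{lem:slide} gives balls of radius $\varepsilon$ in $\mW$ on which $\Theta$ tends to zero uniformly. Infinitely many of them have a common point, which is absurd. Finally, a linear map $\tau$ which sends the disc of radius $r$ about $\Lambda$ to a disc of small diameter satisfies $\|\tau\|\lesssim\|\tau|_\Lambda\|/r$.
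\end{proof}

\section{The vector field is a translation}
\label{sec:translation}

\begin{prop}
\label{prop:flat}
The set $W$ is a complete plane wave with $\kappa\Pi=0$, and $\kappa=0$ outside $W$.
\end{prop}

\begin{proof}
Suppose that $G_1\neq\emptyset$, and choose $V\subset G_1$ as in Proposition~\ref{prop:types}. It is not of type (b). Shrink $V$ so that $\tr(\kappa|_\Pi)$ vanishes either nowhere or identically on it. On the union of the leaves through $V$, let $\Theta$ be the norm of $\tr(\kappa|_\Pi)$ in the first case, and of $\kappa|_\Pi$ in the second. In the second case $\kappa|_\Pi$ takes values in $\Hom(\Pi/\Lambda,\Lambda)$. So, after shrinking $V$ again, at the end of a leafwise path $c$ from $V$ we have $\Theta\asymp\lambda(c)^{-2}$ or $\Theta\asymp\lambda(c)^{-3}$, respectively. Since $\Theta$ is bounded, $\lambda(c)\gtrsim1$. Lemma~\ref{lem:fat} then gives $\|\tau(c)\|\lesssim\nu'(c)$.

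In type (c) the orbits are leafwise, and $A_t|_\Pi$ is a scalar multiple of $\tau$. Hence $1\lesssim\|A_t|_\Pi\|\lesssim\mu_t^{-1}$, which contradicts the unboundedness of $\mu$.

In type (a), Lemma~\ref{lem:stable}(1) shows that $\Phi$ is injective on a small transverse disc $D$. By Lemma~\ref{lem:stable}(2), distinct points of $D$ lie on distinct leaves. The leaves of $G_1$ have uniformly bounded geometry because $d\geq d_0$. Those through $D$ are noncompact, since the images of a compact one would be leaves of $G_1$ with diameters tending to zero. Hence they have infinite volume. The projection of their union onto $D$ has Jacobian $\asymp\lambda^{-2}\lesssim1$. By the coarea formula $M$ has infinite volume, which is absurd.

Thus $G_1=\emptyset$. By Lemmas~\ref{lem:complete} and~\ref{lem:continue}, $G=\{\kappa\neq0\}$. Since $\Lambda\neq L$, \eqref{eqn:typeN} shows that $G=W$.
\end{proof}

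By~\eqref{eqn:typeN}, along a leafwise path in $W$ the norm of $\kappa$ changes by a factor
\begin{equation}
\label{eqn:size}
\asymp\lambda^{-4}\nu'^2=\nu^4/\nu'^2=\nu^6/|\det\tau|^2 .
\end{equation}
The same holds along orbits, with $A_t|_\Pi$ in place of $\tau$.

On any plane wave with $\kappa\Pi=0$, the endomorphism $m:=s|_\Pi$ is parallel. Trivialize $\Pi$ locally by parallel sections and fix a constant norm. The local leaves are then parametrized by $\Lambda\in\bP(\Pi)$, and $X$ permutes them by $e^{tm}$. Let $\Theta(\Lambda)$ be the value of $|F|$ in~\eqref{eqn:typeN} when $y$ and $f$ are unit vectors for this norm. The invariance of $\kappa$ means that
\begin{equation}
\label{eqn:invariance}
\Theta(e^{tm}\Lambda)=\Theta(\Lambda)\,\frac{|e^{tm}y|^6}{|y|^6\,|\det e^{tm}|^2}.
\end{equation}

\begin{prop}
\label{prop:translation}
We have $s\Pi=0$ on $W$.
\end{prop}

\begin{proof}
If $m$ is a scalar $\alpha$, then~\eqref{eqn:invariance} gives $\Real\alpha=0$, and $\tr s=0$ gives $\alpha=0$. So suppose that $m$ is not scalar on some component of $W$. Only type (a) of Proposition~\ref{prop:types} can occur there. Let $x$ be any point of this component which is stable for some sequence $(t_k)$ and at which $\Lambda$ is not an eigenline of $m$. Pass to a subsequence as in Lemma~\ref{lem:stable}, and let $p_k:=\phi_{t_k}(x)\to p$.

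\emph{Step 1. Let $\gamma$ be a path from $x$ along which the translate of $\Pi$ does not contain $L$, and $\Lambda$ is never an eigenline of the translate of $m$. Then all points of $\gamma$ are stable.}

Suppose that $\gamma(u)$ is stable for $u<u_0$. Near these points the plane of Lemma~\ref{lem:stable} is the translate of $\Pi$. It is annihilated by $\kappa$, by uniqueness, so $s|_\Pi$ is the translate of $m$. Thus $\xi$ and $s\xi$ are independent modulo $\Pi$ for $u\leq u_0$, and
\[ \nabla_{\dot\gamma}\xi=c_1s\xi+c_2\xi+w,\qquad w\in\Pi, \]
with $c_1$, $c_2$ and $w$ bounded. By Lemma~\ref{lem:stable}(1), the development of $\gamma$ avoids $\ker B$, while $\Pi\subset\ker B$. Since $A_k$ commutes with $s$, the speed of $\phi_{t_k}\circ\gamma$ is at most $C+o(1)e^{Cl}$, where $l$ is the length of $\phi_{t_k}\circ\gamma$ traversed so far. These lengths are therefore bounded on $[0,u_0]$, and $\gamma(u_0)$ is stable. Lemma~\ref{lem:open} completes the step.

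\emph{Step 2. A small ball $N$ about $p$ is a plane wave with $\kappa\Pi=0$, and $\Lambda_p$ is an eigenline of $m$.}

Extend $\Pi$ and $m$ to $N$ by radial translation from $p_k$. Since $d(p_k)\geq d_0$, the points at which $\Lambda$ is an eigenline form a submanifold of codimension two, which almost every radial path avoids. Apply Step~1 to the preimages of these paths under $\phi_{t_k}$. We find that the extension is parallel and annihilated by $\kappa$ on a dense subset of $N$, and hence on $N$. By Lemma~\ref{lem:continue} it does not depend on $k$.

The maps $A_k|_\Pi\colon\Pi_x\to\Pi_{p_k}\cong\Pi_p$ intertwine $m$, and they describe the action of $\phi_{t_k}$ on the leaves near $x$. Rescale them to have norm one and pass to a limit. If the limit were invertible, then~\eqref{eqn:size} would give $0<|\kappa|\lesssim\mu_k^{-2}$ on a fixed set of leaves of $N$, which is absurd. So the limit has rank one, and its kernel and image are eigenlines. The image is $\Lambda_p$.

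Let $\alpha$ be the eigenvalue of $m$ on $\Lambda_p$, and let $\beta$ be the other one. The function $\Theta$ is bounded near $\Lambda_p$, and it is nonzero at $\Lambda_{p_k}\neq\Lambda_p$.

\emph{Step 3. It is impossible that $\alpha\neq\beta$ and $\Real\alpha=\Real\beta$.}

In this case the orbits of $e^{tm}$ near $\Lambda_p$ are circles, so~\eqref{eqn:invariance} gives $\Real\alpha=0$. Choose $T>0$ such that $e^{Tm}$ is scalar; it has modulus one. The orbit $\phi_t(p)$, $0\leq t\leq T$, is leafwise in the plane waves $\phi_t(N)$. For large $k$ the orbit of $p_k$ follows it, and at time $T$ it has returned to the same point of $\bP(\Pi)$. So this orbit segment is homotopic, within these plane waves, to a leafwise path.

Pulling back by $\phi_{t_k}$, we get a leafwise path $c$ from $x$ to $\phi_T(x)$ with $A_T|_\Pi=\tau(c)e^{Tm}$. Up to a scalar, $A_T(x)$ is therefore translation along $c$ composed with $1+B'$, for some $B'\in\ft(\Pi)$. By~\eqref{eqn:size}, $\nu^4\lesssim\mu_k^{-2}$ both at $x$ and at a nearby point on another leaf. Hence $\|A_k|_\Pi\|\to0$, and $A_kB'A_k^{-1}\to0$. The paths $\phi_{t_k}\circ c$ shrink to $p$ by Lemma~\ref{lem:stable}(2). We conclude that $\phi_T(p)=p$ and that $A_T(p)$ is scalar. Then $\phi_T$ is the identity, contradicting~\eqref{eqn:proper}.

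\emph{Step 4. After possibly replacing $X$ by $-X$, both eigenvalues of $m$ have negative real part, $t_k\to+\infty$, and the forward orbit of $x$ converges to a zero of $X$.}

If $\Real\alpha\neq\Real\beta$, choose the sign so that $\Real\beta<\Real\alpha$. Then $\Lambda_p$ attracts nearby lines, and~\eqref{eqn:invariance} forces $4\Real\alpha-2\Real\beta\leq0$. So $\Real\beta<\Real\alpha<0$.

If $\alpha=\beta$, then $m$ is a Jordan block. In at least one time direction, $e^{tm}\Lambda_{p_k}$ converges to $\Lambda_p$ along a curve whose length tends to zero with $k$. In that direction $\Theta$ grows like $t^6e^{2t\Real\alpha}$. So $\Real\alpha\neq0$, and if we choose the sign so that $\Real\alpha<0$, that direction is forward.

In both cases the curve $e^{tm}\Lambda_{p_k}$, $t\geq0$, has length tending to zero. The plane $\Pi$ has a unique $s$-invariant complement, which is dual to it and is preserved by $A_k$. Since $\Pi\subset\ker B$, the $\Pi$-component of a unit vector $\xi$ at $p_k$ tends to zero. Under $e^{ts}$, $t\geq0$, it decays exponentially relative to the other component, which moves as the annihilator of $e^{tm}\Lambda_{p_k}$. So the development $e^{ts}\xi$ of the forward orbit of $p_k$ has length tending to zero, and so does the orbit. If $t_k\to-\infty$, then $x$ lies on all of these orbits, and $X(x)=0$, which is false. Hence $t_k\to+\infty$, and the forward orbit of $x$ has finite length.

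\emph{Step 5. Conclusion.}

Take a small open set $V$ of such points $x$, with compact closure in $U$. By Step~4, no point of $V$ is stable for a sequence of negative times, and no forward orbit returns to $V$ infinitely often. If $\mu$ were bounded on $V'\times(-\infty,0]$ for some nonempty open $V'\subset V$, the sets $\phi_{-j}(V')$ would have volumes bounded below, and some point would lie in infinitely many of them. So Lemma~\ref{lem:unbounded} applies, and $s^2$ is a nonnegative scalar on an open subset of $V$. Since both eigenvalues of $m$ have negative real part, $m$ is scalar. This is a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:structure}}
\label{sec:proof}

By Proposition~\ref{prop:translation}, $X$ is tangent to $\mF$ on $W$, so $\kappa(\cdot,X)=0$ on $M$. Thus $s$ is parallel on $M$, with $s^2=0$. If $s$ has rank two, its image is a parallel plane on $M$ which extends $\Pi$ and is annihilated by $\kappa$ and $s$. If $s$ has rank one, then locally $s=\pm B_{e_0}$ for a parallel null tractor $e_0$ with $|e_0|\asymp1$. In that case $e_0\in\Pi$ on $W$, and $U=\{\lp\xi,e_0\rp\neq0\}$. The complement of $U$ is a submanifold of codimension two, apart from isolated points, so $U$ is connected.

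Call a leaf \emph{$C$-tame} if $\|\tau(c)\|\leq C$ for all paths $c$ in it. Call a complete plane wave \emph{tame} if $\kappa\Pi=0$, $s\Pi=0$, and its leaves are $C$-tame for a single $C$. On a tame plane wave, $A_t$ is bounded on $\Lambda^\perp=L+\Pi$. By~\eqref{eqn:proper}, $\Lambda^\perp$ is exactly the set of tractors with bounded orbit. So $\Lambda$ and $\Pi=\Lambda+\nabla\Lambda$ are unique, and the union $\mO$ of all tame plane waves is a complete plane wave. The leaves through a compact subset of $\mO$ are uniformly tame.

Since $s\in\ft(\Pi)$ is parallel, $\sigma$ changes by a factor $\asymp\nu'(c)^2$ along a leafwise path $c$ in $W$ or in $\mO$.

\begin{lem}
\label{lem:tame}
$W\cap U\subset\mO$.
\end{lem}

\begin{proof}
Consider leafwise paths from a small open set with compact closure in $W\cap U$. Since $\sigma$ is bounded, $\nu'\lesssim1$. By~\eqref{eqn:size}, Lemma~\ref{lem:fat} applies with $\Theta=|\kappa|$, and $\|\tau\|\lesssim\nu$. Since $\kappa$ is bounded, $\nu^2\lesssim\nu'$. At the end of the path, therefore,
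\[ 1\lesssim|s|\lesssim\|\tau\|^2\lesssim\nu^2\lesssim\nu'\lesssim1 . \]
So $\tau$ and $\tau^{-1}$ are bounded.
\end{proof}

\begin{lem}
\label{lem:tube}
Let $\Gamma$ be a $C$-tame leaf of $\mO$. Suppose that either
\begin{enumerate}
\item $\Pi$ extends to a parallel plane on $M$ annihilated by $\kappa$ and $s$, or
\item $s$ has rank one and $|\sigma|\geq1/C$ on $\Gamma$.
\end{enumerate}
Then $\mO$ contains a neighborhood of $\Gamma$ whose radius depends only on $C$.
\end{lem}

\begin{proof}
Pull everything back to a normal tube of small radius around the universal cover of $\Gamma$. Along $\Gamma$, $\Pi$ has a bounded parallel frame with bounded inverse. Extend this frame by radial translation. It suffices to show that the extension is parallel. Indeed, the leaves are then the level sets of $\Lambda\in\bP(\Pi)$. Those near $\Gamma$ stay in the tube, so they are complete and uniformly tame. By the uniqueness above, the plane descends to $M$.

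In case (1) there is nothing more to prove. In case (2) the frame may be taken to be $(e_0,y)$, where $y$ spans $\Lambda$ along $\Gamma$. Normalize $\xi$ by $\lp\xi,e_0\rp=1$, so that $|\xi|\asymp1$. The function $w:=\lp\xi,y\rp$ has modulus comparable to the distance to $\Gamma$. We work in the star-shaped tube $\{|w|<r\}$, with $r$ small in terms of $C$.

At a point $q\in W$ of the tube, let $y_q$ be a unit vector spanning the line $\Lambda$ of $W$, so that $\kappa(q)$ takes values in $\bR B_{y_q}$. Set
\[ \eta:=\sup_q|\lp y_q,y\rp|, \]
with $\eta=0$ if there are no such points. The classes of $y$ and $y_q$ are null vectors of norm $\asymp1$ in $e_0^\perp/e_0$, which has signature $(1,1)$. So $|\lp y_q,y\rp|$ is comparable to the angle between them. Now $\nabla y$ is an integral of $\kappa y$ along a radial segment, and all the vectors $y_{q'}$ on that segment make an angle $O(\eta)$ with $y$. Hence
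\begin{equation}
\label{eqn:errors}
|\nabla y|\lesssim r\eta,\qquad |\lp y_q,\nabla y\rp|\lesssim r\eta^2 .
\end{equation}

Suppose that $\eta>0$, and choose $q$ with $|\lp y_q,y\rp|\geq\eta/2$. Move along the leaf of $W$ through $q$ so that $\nabla\xi=\zeta y'$. Here $y'$ is the parallel translate of $y_q$, and $\zeta$ is a function of modulus one which we are free to choose. Choose a null section $y^*$ of $e_0^\perp$ with $\lp y,y^*\rp=1$, bounded together with its derivative. Write $y'\equiv\alpha y+\beta y^*\bmod e_0$, so that $\beta=\lp y',y\rp$. As long as $|y'|\asymp1$ and the path stays in the tube, \eqref{eqn:errors} gives
\[ \dot\alpha=O(\eta),\qquad \dot\beta=O(r\eta^2),\qquad \dot w=\zeta\beta+O(r\eta). \]
For a time $O(r/\eta)$ we therefore have $|y'|\asymp1$ and $|\beta|\geq\eta/3$. Choose $\zeta$ so that $\zeta\beta$ is a negative multiple of $w$. Then $|w|$ decreases at a rate of at least $\eta/4$, and it reaches zero within time $4r/\eta$. We arrive at a point of $\Gamma\cap W$ where $\lp y',y\rp\neq0$. This contradicts $\kappa y=0$ on $\Gamma$. Hence $\eta=0$, and $\nabla y=0$ by~\eqref{eqn:errors}.
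\end{proof}

\begin{lem}
\label{lem:closed}
$\mO=M$.
\end{lem}

\begin{proof}
Let $\Omega=M$ if $s$ has rank two, and $\Omega=U$ if it has rank one. By Lemma~\ref{lem:tame}, $\mO$ meets the connected set $\Omega$. We first show that it contains $\Omega$.

Suppose that $p\in\Omega\cap\partial\mO$. Call a leaf \emph{deep} if it passes through the center of a ball of radius $\varepsilon$ contained in $\mO$, with $\varepsilon$ as in Lemma~\ref{lem:slide}. These centers form a compact subset of $\mO$, so the deep leaves are uniformly tame. By Lemma~\ref{lem:tube}, some neighborhood $N$ of $p$, with compact closure in $\Omega$, meets no deep leaf.

Take $x\in\mO$ very close to $p$, and a disc through $x$ normal to its leaf. Let $\Delta\subset\bP(\Pi_x)$ be the largest round disc centered at $\Lambda_x$ which parametrizes, by way of $\Lambda$, a piece $\Sigma\subset\mO$ of the normal disc containing $x$. The disc $\Delta$ is small, since otherwise the leaves through $\Sigma$ would cover a ball containing $p$. So $\bar\Sigma\subset N$, and $\bar\Sigma$ contains a point $p'\notin\mO$.

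Let $c$ be a leafwise path from any point of $\Sigma$. Then $\diam\tau(c)\Delta<\delta$, since otherwise Lemma~\ref{lem:slide}, applied to an initial segment of $c$, would give a deep leaf through $\Sigma$. By the same lemma, $c$ slides to a leafwise path from $x$, whose translation differs from $\tau(c)$ by bounded factors. Hence the leaves through $\Sigma$ are uniformly tame. Lemma~\ref{lem:tube} now gives $p'\in\mO$, a contradiction.

In the rank one case we have shown that $U\subset\mO$. In a small ball, extend $\Pi$ by radial translation from a point of $U$. Almost every radial path stays in $U$, so the extension agrees with $\Pi$ on a dense set and is parallel. Thus $\Pi$ extends to $M$, and hypothesis (1) of Lemma~\ref{lem:tube} holds. Repeating the argument with $\Omega=M$ finishes the proof.
\end{proof}

\begin{lem}
\label{lem:metric}
The bundle $\Pi$ has a smooth positive definite Hermitian metric which is parallel along the leaves.
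\end{lem}

\begin{proof}
By compactness, all leaves are uniformly tame. The norm $v\mapsto\sup_c|\tau(c)v|$ is leafwise parallel, lower semicontinuous, and comparable to the background norm. Its John ellipsoid defines a Borel, leafwise parallel Hermitian metric $g$, bounded above and below. In a local parallel trivialization, $g$ is a function of $z=\Lambda$ on a disc in $\bP(\Pi)$ of uniform size. Let $d_{z'}$ and $dA_{z'}$ be the Fubini--Study distance and area form determined by $g(z')$, and set
\[ \tilde g(z):=\int\chi\bigl(d_{z'}(z,z')^2\bigr)\,g(z')\,dA_{z'}(z'). \]
Here $\chi\geq0$ is smooth with sufficiently small support, and $\chi(0)>0$. This expression is smooth in $z$, positive definite, and independent of the trivialization.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:structure}]
By~\cite{Iwasawa}, the connected Lie group $\Aut_0(M)$ is a product $KE_1\dotsm E_r$, where $K$ is a compact subgroup and the $E_j$ are closed one-parameter subgroups isomorphic to $\bR$. If $r=0$, average $\theta$ over $K$. If $|S|^2$ vanishes nowhere, then normalizing $|S|^2=\pm1$ singles out an invariant contact form.

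Otherwise $|S|^2\equiv0$ by Lemma~\ref{lem:recurrence}, and the results above apply to every CR vector field whose flow is not relatively compact. By Lemma~\ref{lem:continue}, these fields all yield the same parallel plane $\Pi$, and $K$ preserves it. Each of them is tangent to $\mF$, and its flow acts on $\Pi$ by leafwise translation. The metric of Lemma~\ref{lem:metric} induces a transverse metric on $TM/\mF\cong\Hom(\Lambda,\Pi/\Lambda)$ which is invariant along the leaves. This proves Theorem~\ref{thm:structure}.

Finally, average the metric of Lemma~\ref{lem:metric} over $K$. The result is still leafwise parallel, so it is preserved by each $E_j$, and hence by $\Aut_0(M)$. It induces an invariant norm on $\Pi/\Lambda$, and thus on the dual line $L$. A norm on $L$ is the same as a trivialization of the oriented line bundle $TM/H$, that is, a contact form $e^\Upsilon\theta$. This proves Theorem~\ref{thm:main}.
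\end{proof}

\end{document}
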